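\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Avoiding corners in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A corner in $\Z^d$ is a set $\{y,y+te_1,\dots,y+te_d\}$ with $t\neq 0$. We give a recursive construction of colorings without monochromatic corners, and deduce that $\{1,\dots,N\}^d$ has a corner-free subset of density at least $\exp(-O_d((\log N)^{1/d}))$. Earlier constructions have the exponent $1/\lceil\log_2(d+1)\rceil$ in place of $1/d$, which comes from Rankin's progression-free sets of 1961. We thus lower the exponent for every $d\geq 3$. As consequences, we obtain a $k$-player number-on-the-forehead protocol of cost $O_k((\log N)^{1/(k-1)})$ for the Exactly-$N$ problem of Chandra, Furst, and Lipton, and new lower bounds for the hypergraph removal lemma and the density Hales--Jewett theorem.
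\end{abstract}

\section{Introduction}

Write $[N]=\{1,\dots,N\}$, and let $e_1,\dots,e_d$ be the standard basis of $\R^d$. A \emph{$d$-dimensional corner} is a set of the form
$$\{y,\ y+te_1,\ \dots,\ y+te_d\},\qquad t\neq 0.$$
Every finite configuration of lattice points is a linear image of a corner, which makes corners the basic patterns of multidimensional Ramsey theory. Let $r_d^{\angle}(N)$ be the largest size of a subset of $[N]^d$ that contains no corner. All logarithms below are to base $2$.

We begin with the results that force corners to appear. Ajtai and Szemer\'edi \cite{AS} proved that $r_2^{\angle}(N)=o(N^2)$, and the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson \cite{FK78} gives $r_d^{\angle}(N)=o(N^d)$ for every $d$. This also follows from the hypergraph removal lemma \cite{G07,NRS,RS} by a reduction of Solymosi \cite{So}, and from the density Hales--Jewett theorem \cite{FK91}. In the plane, Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS} proved the quasipolynomial bound $r_2^{\angle}(N)\leq N^2\exp(-(\log N)^{\Omega(1)})$.

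This paper concerns constructions. The map $y\mapsto y_1+2y_2+\dots+dy_d$ turns a corner into an arithmetic progression with $d+1$ terms. The progression-free sets of Behrend \cite{Be} and Rankin \cite{Ra} therefore give
\begin{equation}\label{eq:rankin}
r_d^{\angle}(N)\geq N^d\,2^{-O_d\left((\log N)^{1/\lceil\log(d+1)\rceil}\right)}.
\end{equation}
The implied constant has since been improved for $d=2$ by Linial and Shraibman \cite{LS} and by Green \cite{Gr}, and for all $d\geq 3$ by Hambardzumyan, Pitassi, Sherif, Shirley, and Shraibman \cite{HPSSS}. These papers use the equivalence, due to Chandra, Furst, and Lipton \cite{CFL}, between corner-free colorings and multiparty communication protocols; see also \cite{BGG,LPS}. To our knowledge, it has remained open whether the exponent of $\log N$ in \eqref{eq:rankin} can be lowered for any $d$. For instance, the best exponent for $d=3$ has been $1/2$, the same as in the plane. The recent lower bounds for van der Waerden numbers \cite{FH,OA} concern progressions of growing length and do not change this exponent.

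Our main result lowers the exponent in every dimension $d\geq 3$. Throughout, we put $C_d=9^d(d+1)!$. We have not optimized this constant.

\begin{thm}\label{thm:corner}
For all $d\geq 1$ and $N\geq 2$, the grid $[N]^d$ can be colored with at most $2^{C_d(\log N)^{1/d}}$ colors so that no corner is monochromatic. In particular,
$$r_d^{\angle}(N)\geq N^d\,2^{-C_d(\log N)^{1/d}}.$$
\end{thm}

The same construction colors Euclidean space $\E^n$ so as to avoid a long range of dilates of a given configuration.

\begin{thm}\label{thm:euclid}
Let $K\subset\E^n$ be a finite set whose affine hull has dimension $d\geq 1$, and let $N$ be a positive integer. Then $\E^n$ can be colored with at most $(d+1)\,2^{C_d(\log(N+1))^{1/d}}$ colors so that no set $y+\alpha K$ with $y\in\E^n$, $\alpha\in\R$ and $1\leq|\alpha|\leq N$ is monochromatic.
\end{thm}

Our construction resembles the framework of Currier, Moore, and Yip \cite{CMY} for avoiding progressions in $\E^n$, which develops the spherical colorings of Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{E73}. It rests on a linear relation among the squared norms of the points of a configuration, whose constant term depends on the size of the configuration and not on its position. The model is
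\begin{equation}\label{eq:model}
|x|^2-2|y|^2+|z|^2=2\alpha^2
\end{equation}
for a three-term progression with gap $\alpha$. Rounding disturbs such a relation in only a few ways, and a suitable coloring of residue classes then rules out monochromatic solutions. We also use a quadratic relation, rounding, and residues. The new point is that our relation has one term for each facet of the corner, and \emph{each term is the side of a corner of one dimension less}. The residue classes can therefore be colored by induction on the dimension.

Several other ingredients have precedents. Treating digit expansions as Euclidean vectors is Behrend's idea \cite{Be}, and iterating such a step is Rankin's \cite{Ra}. Carry vectors are recorded as in \cite{LS,HPSSS}. In dimension two, an inner product with one argument held fixed appears in Beker's construction of skew corner-free sets \cite{Bek}.

Finally, we give three applications. In the \emph{Exactly-$N$ problem} \cite{CFL} there are $k$ players and $k$ integers $z_1,\dots,z_k\in\{0,\dots,N\}$, and player $j$ sees all of them except $z_j$. The players write bits on a common board until they all know whether $z_1+\dots+z_k=N$. We write $K^{(d)}_{d+1}$ for the complete $d$-uniform hypergraph on $d+1$ vertices. A \emph{combinatorial line} in $[k]^n$ is obtained from a word in $([k]\cup\{*\})^n$ with at least one star by replacing all the stars with $j$, for $j=1,\dots,k$.

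\begin{thm}\label{thm:apps}
Let $d\geq 2$ and $k=d+1$.
\begin{enumerate}
\item For every $N\geq 1$, the Exactly-$N$ problem with $k$ players has a deterministic protocol that uses at most $C_d(\log (kN))^{1/d}+k$ bits.
\item There is $c_d>0$ with the following property. For every sufficiently small $\ve>0$, there are arbitrarily large $n$ and $d$-uniform hypergraphs on $n$ vertices that contain at least $\ve n^d$ edge-disjoint copies of $K^{(d)}_{d+1}$, but at most $2^{-c_d(\log(1/\ve))^d}n^{d+1}$ copies in total.
\item For every $n\geq 1$, the set $[k]^n$ can be colored with at most $2^{C_d(\log(n+1))^{1/d}}$ colors so that no combinatorial line is monochromatic. In particular, it has a line-free subset of density at least $2^{-C_d(\log(n+1))^{1/d}}$.
\end{enumerate}
\end{thm}

In each part, the best earlier bound we know of has $\lceil\log k\rceil$ in the exponent where ours has $d=k-1$. See \cite{BGG,HPSSS} for (1), the combination of \cite{Ra} and \cite{So} for (2), and Polymath \cite{Po} and Shraibman \cite{Sh} for (3).

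\section{A general framework}\label{sec:framework}

This section contains two lemmas, one quadratic and one about rounding, and the recurrence that they yield. It is convenient to write corners in symmetric coordinates. For an abelian group $G$ and an integer $k\geq 2$, let
$$H_k(G)=\{p\in G^k: p_1+\dots+p_k=0\}.$$
Given $x\in G^k$ and $j\in[k]$, let $x^{(j)}$ be \emph{the unique point of $H_k(G)$ that agrees with $x$ outside coordinate $j$}. We call $x^{(1)},\dots,x^{(k)}$ the vertices of the \emph{simplex of $x$}, and we call $s=x_1+\dots+x_k$ its \emph{side}. Thus $x^{(j)}$ arises from $x$ by replacing $x_j$ with $x_j-s$. The vertices all equal $x$ if $s=0$, and they are distinct otherwise. A homomorphism $G\to G'$, applied to each coordinate, takes a simplex to a simplex and its side to the new side.

A coloring of $H_k(G)$ is \emph{good} if every monochromatic simplex has side $0$. Let $\chi_k(m)$ be the least number of colors in a good coloring of $H_k(\Z_m)$, where $\Z_m=\Z/m\Z$. Giving each point its own color shows that $\chi_k(m)$ is finite and that
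\begin{equation}\label{eq:base}
\chi_2(m)\leq m.
\end{equation}

We first find the relation that takes the place of \eqref{eq:model}. Let $k\geq 3$ and $D\geq 1$. For $a\in[k]$, let $a'$ be the least element of $[k]\setminus\{a\}$. We define a map $\pi_a:(\Z^D)^k\to\Z^{k-1}$, with the coordinates of $\Z^{k-1}$ indexed by $b\in[k]\setminus\{a\}$, by
$$
\pi_a(P)_b=
\begin{cases}
\ip{P_a}{P_b}+|P_a|^2 & \text{if } b=a',\\
\ip{P_a}{P_b} & \text{if } b\neq a'.
\end{cases}
$$
This is row $a$ of the Gram matrix of $P_1,\dots,P_k$, with the diagonal entry added to one of the other entries.

\begin{lem}\label{lem:gram}
Each $\pi_a$ maps $H_k(\Z^D)$ into $H_{k-1}(\Z)$. Suppose that the simplex of $X\in(\Z^D)^k$ has side $S$. Then, for each $a\in[k]$, the $k-1$ points $\pi_a(X^{(j)})$ with $j\neq a$ are the vertices of a simplex in $H_{k-1}(\Z)$ with side $\sigma_a=\ip{X_a}{S}$. These sides satisfy
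\begin{equation}\label{eq:identity}
\sigma_1+\dots+\sigma_k=|S|^2.
\end{equation}
\end{lem}

\begin{proof}
The coordinates of $\pi_a(P)$ add up to $\ip{P_a}{P_1+\dots+P_k}$. This proves the first assertion, and it shows that the simplex of $\pi_a(X)$ has side $\ip{X_a}{S}$.

Let $j\neq a$. Coordinate $b$ of $\pi_a(P)$ depends only on $P_a$ and $P_b$, so $\pi_a(X^{(j)})$ agrees with $\pi_a(X)$ outside coordinate $j$. It also lies in $H_{k-1}(\Z)$. Hence $\pi_a(X^{(j)})=\pi_a(X)^{(j)}$, as required. Finally, $\sum_a\ip{X_a}{S}=\ip{S}{S}$.
\end{proof}

Coloring the images under the maps $\pi_a$ according to their residues gives the following.

\begin{cor}\label{cor:gram}
Let $k\geq 3$, and let $D$ and $M$ be positive integers. There is a coloring of $H_k(\Z^D)$ with at most $\chi_{k-1}(M)^k$ colors that has the following property. If the simplex of $X$ is monochromatic, and its side $S$ satisfies $|\ip{X_a}{S}|<M$ for all $a\in[k]$, then $S=0$.
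\end{cor}

\begin{proof}
Fix a good coloring $g$ of $H_{k-1}(\Z_M)$ with $\chi_{k-1}(M)$ colors, and give $P\in H_k(\Z^D)$ the color
$$\big(g(\pi_1(P)\bmod M),\ \dots,\ g(\pi_k(P)\bmod M)\big).$$
Suppose that the simplex of $X$ is monochromatic. By Lemma~\ref{lem:gram}, for each $a$ the points $\pi_a(X^{(j)})\bmod M$ with $j\neq a$ form a simplex with side $\sigma_a\bmod M$, and $g$ is constant on it. Thus $M$ divides $\sigma_a$. If $|\sigma_a|<M$ for all $a$, then every $\sigma_a$ is zero, and \eqref{eq:identity} gives $S=0$.
\end{proof}

Next, we need to apply maps that are not homomorphisms, such as the floor function or a digit expansion. The following lemma says that such a map preserves a simplex whenever it makes the same error at every vertex.

\begin{lem}\label{lem:round}
Let $\phi:G\to G'$ be any map between abelian groups. For $p\in H_k(G)$, put
$$w(p)=\phi(p_1)+\dots+\phi(p_k),\qquad \Phi(p)=\big(\phi(p_1)-w(p),\ \phi(p_2),\ \dots,\ \phi(p_k)\big)\in H_k(G').$$
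Suppose that the simplex of $x\in G^k$ has side $s$, and that $w$ takes the same value $w_0$ at all of its vertices. Let $X=(\phi(x_1)-w_0,\phi(x_2),\dots,\phi(x_k))$. Then $\Phi(x^{(j)})=X^{(j)}$ for all $j$, and the simplex of $X$ has side
$$S=\phi(x_1)-\phi(x_1-s).$$
\end{lem}

\begin{proof}
Since $w(x^{(j)})=w_0$, the point $\Phi(x^{(j)})$ agrees with $X$ outside coordinate $j$. It lies in $H_k(G')$, so it equals $X^{(j)}$. The side is the first coordinate of $X-X^{(1)}$, which is $(\phi(x_1)-w_0)-(\phi(x_1-s)-w_0)$.
\end{proof}

Together, these results give a recurrence that trades one vertex of the simplex for a much smaller modulus.

\begin{prop}\label{prop:recurrence}
Let $k\geq 3$, $q\geq 2$ and $D\geq 1$ be integers, and let $1\leq m\leq q^D$. Then
$$\chi_k(m)\leq k^D\,\chi_{k-1}(kDq^2)^k.$$
\end{prop}

\begin{proof}
For $z\in\Z_m$, let $\phi(z)\in\{0,\dots,q-1\}^D\subset\Z^D$ be the vector of base-$q$ digits of the representative of $z$ in $\{0,\dots,m-1\}$. The map $\phi$ is injective. Define $w$ and $\Phi$ as in Lemma~\ref{lem:round}.

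We first show that $w$ takes at most $k^D$ values on $H_k(\Z_m)$. Write $w(p)=(v_0,\dots,v_{D-1})$, so that $0\leq v_i<kq$ for each $i$. The representatives of $p_1,\dots,p_k$ add up to a multiple of $m$, and so
$$v_0+v_1q+\dots+v_{D-1}q^{D-1}=hm\qquad\text{for some } h\in\{0,\dots,k-1\}.$$
There are $k$ choices for $h$. For $0\leq i\leq D-2$, the numbers $h,v_0,\dots,v_{i-1}$ determine $v_i$ modulo $q$, which leaves at most $k$ choices for $v_i$. The last entry $v_{D-1}$ is then determined. This gives at most $k\cdot k^{D-1}$ possibilities.

Let $f$ be the coloring of Corollary~\ref{cor:gram} with $M=kDq^2$, and give $p\in H_k(\Z_m)$ the color
$$\big(w(p),\ f(\Phi(p))\big).$$
This uses at most $k^D\chi_{k-1}(M)^k$ colors, so it remains to check that the coloring is good.

Suppose that the simplex of $x$ is monochromatic, and let $s$ be its side. Then $w$ is constant on its vertices. Take $X$ and $S$ as in Lemma~\ref{lem:round}. The simplex of $X$ is monochromatic under $f$. The entries of $S=\phi(x_1)-\phi(x_1-s)$ and of $X_2,\dots,X_k$ have absolute value less than $q$. Hence the entries of $X_1=S-X_2-\dots-X_k$ have absolute value less than $kq$. It follows that
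$$|\ip{X_a}{S}|<D\cdot kq\cdot q=M\qquad\text{for every } a\in[k].$$
Corollary~\ref{cor:gram} now gives $S=0$, that is, $\phi(x_1)=\phi(x_1-s)$. Since $\phi$ is injective, $s=0$.
\end{proof}

\subsection{Outline of the proofs}

Fix $d$ and start with $k=d+1$. One application of Proposition~\ref{prop:recurrence} adds $O_d(D)$ bits to the color, divides the logarithm of the modulus by about $D/2$, and lowers $k$ by one. After $d-1$ rounds we reach $k=2$, with a bounded number of moduli of about $(\log m)/D^{d-1}$ bits each. At that point we record the residues in full, using \eqref{eq:base}. The two costs balance when $D$ is about $(\log m)^{1/d}$. All three theorems are then deduced from the resulting bound on $\chi_{d+1}(m)$.

\begin{rem}
It is useful to compare this with Rankin's recursion. On a progression, the squared norm is a quadratic polynomial in the index (see \cite[Corollary 2.3]{CMY}), and each further round doubles the degree. Since there are only $k$ points, this can be done only about $\log k$ times. In Lemma~\ref{lem:gram}, the vector $X_a$ is common to all the vertices but one. On that facet the quadratic map $\pi_a$ is affine, so a round costs one vertex and the degree does not grow.
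\end{rem}

\section{Proof of Theorem~\ref{thm:corner} and Theorem~\ref{thm:euclid}}

We first solve the recurrence.

\begin{prop}\label{prop:main}
For all integers $d\geq 1$ and $m\geq 2$, we have $\log\chi_{d+1}(m)\leq C_d(\log m)^{1/d}$.
\end{prop}

\begin{proof}
We use induction on $d$. The case $d=1$ follows from \eqref{eq:base}. Let $d\geq 2$, and set
$$u=(\log m)^{1/d}\geq 1,\qquad D=\lceil u\rceil,\qquad q=2^{\lceil u^{d-1}\rceil},\qquad M=(d+1)Dq^2.$$
Then $q^D\geq 2^{u^d}=m$. We have $\log(d+1)\leq d$, $\log D\leq D-1\leq u^{d-1}$, and $\log q\leq 2u^{d-1}$. Therefore
$$\log M\leq(d+5)u^{d-1}\leq(7u)^{d-1},$$
and the induction hypothesis gives $\log\chi_d(M)\leq 7C_{d-1}u$. Applying Proposition~\ref{prop:recurrence} with $k=d+1$, and using $D\leq 2u$, we obtain
$$\log\chi_{d+1}(m)\leq 2du+7(d+1)C_{d-1}u\leq 9(d+1)C_{d-1}u=C_du.\qedhere$$
\end{proof}

To return to ordinary coordinates, define $\iota:\R^d\to H_{d+1}(\R)$ by
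$$\iota(y)=(y_1,\dots,y_d,-y_1-\dots-y_d).$$
Given $y\in\R^d$ and $t\in\R$, let $x=(y_1,\dots,y_d,-y_1-\dots-y_d-t)$. The simplex of $x$ has side $-t$, and
\begin{equation}\label{eq:iota}
x^{(j)}=\iota(y+te_j)\quad(1\leq j\leq d),\qquad x^{(d+1)}=\iota(y).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:corner}}

Take a good coloring of $H_{d+1}(\Z_N)$ with $\chi_{d+1}(N)$ colors, and give $y\in[N]^d$ the color of $\iota(y)\bmod N$. A corner $\{y,y+te_1,\dots,y+te_d\}$ in $[N]^d$ has $0<|t|<N$. By \eqref{eq:iota}, its image is a simplex whose side $-t$ is nonzero in $\Z_N$. Hence the corner is not monochromatic. Proposition~\ref{prop:main} bounds the number of colors, and a largest color class gives the bound on $r_d^{\angle}(N)$. \qed

\begin{rem}
The proof does not apply to arithmetic progressions, where no coordinate is shared by several points, and we obtain no improvement of Rankin's bound for them. For $d=2$ we recover only Behrend's exponent. We do not know whether $1/d$ is the correct exponent for any $d\geq 2$.
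\end{rem}

\subsection{Proof of Theorem~\ref{thm:euclid}}

Put $k=d+1$. Choose affinely independent points $v_0,\dots,v_d\in K$, and a linear map $L:\E^n\to\R^d$ with $L(v_j-v_0)=e_j$ for $1\leq j\leq d$. By \eqref{eq:iota}, the image of $y+\alpha K$ under $\iota\circ L$ contains a simplex with side $-\alpha$. It therefore suffices to color $H_k(\R)$ so that no simplex whose side $s$ satisfies $1\leq|s|\leq N$ is monochromatic.

We apply Lemma~\ref{lem:round} to the map $\phi:\R\to\Z$ given by $\phi(z)=\floor{z}$. As in \cite[Corollary 2.2]{CMY}, the rounding error has few possible values: if $p_1+\dots+p_k=0$, then
$$w(p)=\floor{p_1}+\dots+\floor{p_k}\in\{-(k-1),\dots,-1,0\}.$$
Let $g$ be a good coloring of $H_k(\Z_{N+1})$ with $\chi_k(N+1)$ colors, and give $p\in H_k(\R)$ the color
$$\big(w(p),\ g(\Phi(p)\bmod(N+1))\big).$$
By Proposition~\ref{prop:main}, the number of colors is within the stated bound.

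Suppose that the simplex of $x$ is monochromatic, and that its side satisfies $1\leq|s|\leq N$. By Lemma~\ref{lem:round}, its image under $\Phi$ is an integer simplex with side $S=\floor{x_1}-\floor{x_1-s}$. Since $|S-s|<1$, we have $1\leq|S|\leq N$. Reducing modulo $N+1$ gives a simplex with nonzero side on which $g$ is constant, a contradiction. \qed

\section{Proof of Theorem~\ref{thm:apps}}

The three deductions follow known reductions, from \cite{CFL}, \cite{So} and \cite{Po} respectively. We include the details. In each of them we choose a modulus $m$, and $g$ denotes a good coloring of $H_k(\Z_m)$ with $\chi_k(m)$ colors.

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
(1) Let $m=kN$, and let $x=(z_1-N,z_2,\dots,z_k)\in\Z_m^k$. The integer $z_1+\dots+z_k-N$ has absolute value less than $m$. Thus the simplex of $x$ has side $0$ if and only if $z_1+\dots+z_k=N$.

The vertex $x^{(j)}$ does not depend on $z_j$, so player $j$ can compute it. Player $1$ writes $g(x^{(1)})$, and each other player $j$ writes one bit to say whether $g(x^{(j)})$ is the same color. If the side is $0$, then all the vertices coincide and all the players agree. If all the players agree, then the side is $0$ because $g$ is good. The cost is $\lceil\log\chi_k(m)\rceil+k-1$ bits, and Proposition~\ref{prop:main} gives the claim.

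\medskip
(2) Let $T=(\log(1/\ve)/(2C_d))^d$, and assume that $\ve$ is so small that $T\geq 1$ and $\ve\leq k^{-2d}$. Put $m=2^{\floor{T}}$. Proposition~\ref{prop:main} gives $\chi_k(m)\leq\ve^{-1/2}$, so a largest color class $A$ of $g$ satisfies
$$\ve^{1/2}m^d\leq|A|\leq m^d.$$

For any integer $b\geq 1$, let $V_1,\dots,V_k$ be disjoint copies of $\Z_m\times\Z_b$, so that there are $n=kmb$ vertices in all. For each $j\in[k]$, we join vertices $(x_i,y_i)\in V_i$, $i\neq j$, by an edge when the unique point of $H_k(\Z_m)$ with coordinates $x_i$, $i\neq j$, lies in $A$. There are no other edges.

As $d\geq 2$, any two vertices of a copy of $K^{(d)}_{d+1}$ lie in a common edge. A copy therefore has one vertex $(x_i,y_i)$ in each $V_i$. Such a choice of vertices forms a copy exactly when $x^{(1)},\dots,x^{(k)}\in A$. Since $g$ is good, this happens exactly when $x\in A$. The total number of copies is thus
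$$|A|b^k\leq m^db^k\leq n^k/m\leq 2^{-T/2}n^{d+1}.$$
The copies with $y\in H_k(\Z_b)$ are pairwise edge-disjoint, because any $d$ vertices of such a copy determine the last one. Their number is
$$|A|b^d\geq\ve^{1/2}(n/k)^d\geq\ve n^d.$$
This proves (2) with $c_d=\frac12(2C_d)^{-d}$.

\medskip
(3) Let $m=n+1$. If a word in $[k]^n$ contains the letter $i$ exactly $n_i$ times, we assign to it the point $(n_1-n,n_2,\dots,n_k)\in H_k(\Z_m)$, and we give it the color of that point under $g$.

Consider a combinatorial line that comes from a word with $t$ stars and $a_i$ occurrences of the letter $i$. Let $x=(a_1-n,a_2,\dots,a_k)\in\Z_m^k$. The simplex of $x$ has side $-t$, and the word obtained by replacing the stars with $j$ is assigned the point $x^{(j)}$. Since $1\leq t\leq n$, the side is nonzero in $\Z_m$, and so the line is not monochromatic. Proposition~\ref{prop:main} bounds the number of colors, and a largest color class is the required line-free set.
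\end{proof}

\end{document}
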